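\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\Pr{{\mathbb P}}
\def\e{\varepsilon}
\def\ee{{\rm e}}
\def\one{{\bf 1}}
\def\Rea{{\rm Re}\,}
\def\Ima{{\rm Im}\,}

\begin{document}
\title[On the dual cascade]{On the dual cascade for the randomly forced Szeg\H{o} and half-wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the cubic Szeg\H{o} equation and the weakly nonlinear cubic half-wave equation on the circle, with a friction on the zero Fourier mode, a small viscosity, and an additive white noise on finitely many modes. We prove that every statistically stationary solution carries the dual cascade predicted by wave turbulence. As the viscosity vanishes, the injected mass flows to the zero mode, while the injected energy flows at a constant rate through an inertial range whose length is at least a negative power of the viscosity. We also obtain an exact law of Yaglom type.
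\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Wave turbulence theory makes a basic prediction about nonlinear Hamiltonian waves which are forced at intermediate frequencies and damped at both ends of the spectrum \cite{ZLF}, \cite{N}. When the viscosity $\nu$ is small, the stationary state should carry a \emph{dual cascade}: mass flows to low frequencies and energy flows to high frequencies, both at rates independent of $\nu$. For the stochastic nonlinear Schr\"odinger equation, Bedrossian \cite{B} made this prediction precise and derived it from unproved conditions on the solutions. The prototype of such conditions, introduced for the Navier--Stokes equations in \cite{BCPW1}, \cite{BCPW2}, is \emph{weak anomalous dissipation},
\begin{equation}\label{WAD}
\nu\, \E\| u\|_{L^2}^2\longrightarrow 0\quad \text{as }\nu \to 0\ .
\end{equation}
Verifying conditions of this kind is the main open problem in this approach, see \cite{LLW} for a recent discussion. Unconditional direct cascades are known for passive scalars \cite{BBP}, for the Burgers equation \cite{BK} and for shell models \cite{FGV}. For damped and driven Schr\"odinger equations, the available results concern inviscid limits of stationary measures \cite{KS}, \cite{K}, lower bounds on high Sobolev norms \cite{HK}, and the derivation of a kinetic equation \cite{GH}. They do not determine the fluxes. To our knowledge, the dual cascade has not been proved for any nonlinear Hamiltonian wave equation with additive noise. The purpose of this paper is to prove it for two such equations.

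\smallskip
We work on $\T=\R/2\pi\Z$ with the normalised measure. We denote by $(f\vert g)$ and $\|f\|$ the inner product and the norm of $L^2$, and we set $D=-i\partial_x$. The first equation is the cubic half-wave equation, which is the model of Majda, McLaughlin and Tabak \cite{MMT} with dispersion relation $|k|$,
\begin{equation}\label{HW}
du+\big (i\kappa |D|u+i|u|^2u+\alpha (u\vert 1)+\nu D^2u\big )\, dt=dW\ .
\end{equation}
After a change of time, $1/\kappa$ is the strength of the nonlinearity, so that large $\kappa$ is the weakly nonlinear regime. The second one is the cubic Szeg\H{o} equation \cite{GG1}, which governs the resonant dynamics of the first one \cite{GG3},
\begin{equation}\label{S}
du+\big (i\Pi (|u|^2u)+\alpha (u\vert 1)+\nu D^2u\big )\, dt=dW\ ,\qquad u\in L^2_+\ .
\end{equation}
Here $\Pi$ is the orthogonal projector onto the space $L^2_+$ spanned by the modes $k\ge 0$. In both cases the force is
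$$W(t,x)=\sum_{k=0}^{k_f}\sigma_kB_k(t)\, \ee^{ikx}\ ,$$
where the $B_k$ are independent standard complex Brownian motions, with $\E |B_k(t)|^2=t$.

We fix $\alpha>0$, $k_f\ge 1$, and $\sigma_1,\dots ,\sigma_{k_f}\ge 0$ not all zero. Unless otherwise stated, the constants $C,c>0$ depend only on these data. The other parameters vary in the range
\begin{equation}\label{range}
0<\nu \le \min (1,\alpha )\ ,\qquad 0<\sigma_0\le 1\ ,\qquad \kappa \ge \nu^{-5}\ .
\end{equation}
A \emph{stationary solution} is an adapted solution, continuous in $t\ge 0$ with values in $C^\infty (\T)$, such that the law of $u(t)$ does not depend on $t$. Such solutions exist, as recalled in Section 2. Our main result establishes \eqref{WAD} with a rate.

\begin{theorem}\label{main}
Under \eqref{range}, every stationary solution of \eqref{HW} or of \eqref{S} satisfies
$$\E \| u\|^2\le C\, \sigma_0^{-1}\, \nu^{-6/7}\ .$$
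\end{theorem}

Without the cubic term, $\E\|u\|^2$ would be of order $\nu^{-1}$, and everything would be dissipated where it is injected. The gain over $\nu^{-1}$ is enough to determine the fluxes. The mass $\|u\|^2$ and the quadratic energy $(|D|u\vert u)$ are injected at the rates
$$\e_0:=\sum_{k\ge 0}\sigma_k^2\ ,\qquad \e_1:=\sum_{k\ge 1}k\sigma_k^2\ .$$
If $P_K$ is the projector onto the modes $|k|\le K$, the mean rates at which the cubic term carries them out of these modes are
$$\mathcal F_0(K):=-2\, \E\, \Ima (|u|^2u\, \vert\, P_Ku)\ ,\qquad \mathcal F_1(K):=-2\, \E\, \Ima (|u|^2u\, \vert\, |D|P_Ku)\ .$$
We write $\Delta_\ell f(x):=f(x+\ell )-f(x)$ and
$$\delta :=\sigma_0^{-1/3}\, \nu^{1/21}\ .$$

\begin{theorem}\label{cascade}
Under \eqref{range}, every stationary solution of \eqref{HW} or of \eqref{S} has the following properties.
\begin{itemize}
\item The friction removes the mass and the viscosity removes the energy,
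$$2\alpha\, \E |(u\vert 1)|^2=\e_0+O(\delta )\ ,\qquad 2\nu\, \E \| |D|^{3/2}u\|^2=\e_1+O(\nu^{7/2})\ ,$$
and the modes $|k|\le K$ contribute at most $CK\delta$ to the latter quantity.
\item For every integer $K\ge 0$,
$$\Big |\mathcal F_0(K)+\sum_{k>K}\sigma_k^2\Big |\le C\delta \ ,\qquad \Big |\mathcal F_1(K)-\sum_{k\le K}k\sigma_k^2\Big |\le CK\delta \ .$$
\item For every $\ell \in \R$,
$$\E \int_\T \Delta_\ell (|u|^2)\, |\Delta_\ell u|^2\, \frac{dx}{2\pi}=-2\e_1\ell +O(|\ell |^3+\delta )\ .$$
\end{itemize}
\end{theorem}

For instance, let the modes $k\ge 1$ be forced in a band $k_-\le k\le k_f$, and take $\sigma_0=\nu^{1/14}$. Then the noise on the zero mode disappears in the limit, and $\delta =\nu^{1/42}$. Below the band, the energy flux tends to $0$ and the whole mass flows downwards. Above the band, the mass flux tends to $0$, and the energy flux tends to $\e_1$ for $k_f\le K\ll \delta^{-1}$. This is the dual cascade. The third statement is the analogue of the laws of Kolmogorov and Yaglom, and holds in the range $\delta \ll |\ell |\ll 1$.

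We stress the scope of these results. The assumption $\sigma_0>0$ cannot simply be dropped, see Section 4.2. We do not claim that the exponents are optimal, and we do not identify the power spectrum. Equation \eqref{HW} with fixed $\kappa$ or with forced negative modes, and the Schr\"odinger equation of \cite{B}, remain open.

\smallskip
The idea of the proof comes from the work of G\'erard and Grellier \cite{GG4} on equation \eqref{S} without noise and viscosity, continued in \cite{GGH}. They observed that a friction on the zero mode dissipates the mass, preserves the momentum, and leaves the Lax pair structure usable. They used this structure to identify the trajectories on which the friction is inactive, and deduced that Sobolev norms tend to infinity for an open set of data. They also showed that the simplest inactive trajectories, the plane waves $c\, \ee^{ix}$, are unstable.

In our setting, the mass balance shows that $(u\vert 1)$ stays of order $1$. A stationary solution with mass of order $\nu^{-1}$ would therefore be almost inactive. We prove that \emph{all} large states whose energy is comparable to their mass are unstable, in a quantitative sense. Let $H$ be the Hankel operator with symbol $\Pi u$, and let
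$$b(z)=\big ((H^2-z)^{-1}\Pi u\, \big\vert\, 1\big )\ ,\qquad \Ima z>0\ .$$
This function is bounded. On the other hand, the Lax pair shows that it solves a scalar equation $db=-izb\, dt+\cdots$, which has the growth rate $\Ima z$. When the mass is large, we find a point $z$ with large imaginary part at which the noise on the zero mode drives this equation with a coefficient bounded from below. The remaining terms are too slow to cancel a white noise during the short time $1/\Ima z$. Hence large states have small probability. The principle that noise expels a system from unstable states is classical, see for instance \cite{P}. The point here is that $b(z)$ provides an unstable coordinate for arbitrary states, without any linearisation.

\smallskip
Section 2 collects the balance laws and the properties of $b(z)$. Section 3 contains the instability estimate and the proof of Theorem \ref{main}. In Section 4 we deduce Theorem \ref{cascade}.

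\section{Generalities on stationary solutions and Hankel operators}

The existence of stationary solutions is standard, compare \cite{KS}. The linear semigroup maps $L^2$ to $L^6$ with norm $O(t^{-1/6})$ for small $t$. A contraction argument with the norm $\sup_t(\|u(t)\|+t^{1/6}\|u(t)\|_{L^6})$ then gives local solutions, which depend continuously on the $L^2$ datum and are smooth for $t>0$. The mass identity \eqref{mass} below makes them global, and bounds the time averages of $\E\|u\|_{H^1}^2$. The Krylov--Bogolyubov theorem provides an invariant measure, which is carried by $C^\infty(\T)$.

From now on $u$ is a stationary solution, and $(\mathcal B_t)$ is the underlying filtration. We set
$$M:=\|u\|^2\ ,\quad \beta :=(u\vert 1)\ ,\quad v:=\Pi u\ ,\quad u_-:=u-v\ ,$$
$$Y:=\||D|^{3/2}v\|^2\ ,\qquad Y_-:=\||D|^{3/2}u_-\|^2\ ,\qquad F:=|u|^2u-|v|^2v\ .$$
Then
\begin{equation}\label{eqv}
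dv=\big (-i\kappa Dv-i\Pi (|v|^2v)-i\Pi F-\alpha \beta -\nu D^2v\big )\, dt+dW\ .
\end{equation}
For equation \eqref{S}, we have $u_-=F=0$, and \eqref{eqv} holds without the term $-i\kappa Dv$. We shall often use the inequality $\|f\|_{L^\infty}^2\le C\|f\|\, \|f\|_{H^1}$.

\subsection{The balance laws}
The following lemma avoids any a priori integrability assumption.

\begin{lemma}\label{drift}
Let $\Phi$ be a real functional such that $d\Phi (u)=a(u)\, dt+dN$, where $N$ is a continuous local martingale with $d\langle N\rangle =q(u)\, dt$. If the positive part $a(u)^+$ and $q(u)$ are integrable, then $a(u)$ is integrable and $\E\, a(u)=0$.
\end{lemma}

\begin{proof}
The process $N-N_0$ is a square integrable martingale, so $X:=\Phi (u(1))-\Phi (u(0))$ has an integrable positive part. Truncate both terms of $X$ to $[-n,n]$. Their difference then has mean zero, it has the sign of $X$, and its modulus increases to $|X|$ as $n\to \infty$. By monotone convergence, $\E X^-=\E X^+$. Hence $\E\, a(u)=\E X=0$.
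\end{proof}

\begin{lemma}\label{masslemma}
We have
\begin{equation}\label{massbal}
2\alpha\, \E |\beta |^2+2\nu\, \E \|Du\|^2=\e_0\ ,
\end{equation}
and, for every integer $p\ge 1$,
\begin{equation}\label{moments}
\E M^p\le C_p\nu^{-p}\ ,\qquad \E \big [M|\beta |^2\big ]\le C\nu^{-1}\ ,\qquad \E \big [M\|u\|_{H^1}^2\big ]\le C\nu^{-2}\ .
\end{equation}
\end{lemma}

\begin{proof}
Set $\mathcal D:=\alpha |\beta |^2+\nu \|Du\|^2$. Since $\nu \le \alpha$, we have $\mathcal D\ge \nu M$. It\^o's formula gives
\begin{equation}\label{mass}
dM=(\e_0-2\mathcal D)\, dt+2\Rea (dW\vert u)\ ,
\end{equation}
and the bracket of the martingale part has density at most $2\e_0M$. Therefore the drift of $M^p$ is at most
$$C_pM^{p-1}-2pM^{p-1}\mathcal D\le C_p'\nu^{1-p}-\nu M^p\ .$$
By localisation and Fatou's lemma, $\E [M(t)^p\vert \mathcal B_0]\le \ee^{-\nu t}M(0)^p+C_p'\nu^{-p}$. Jensen's inequality and stationarity yield
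$$\E \min (M^p,n)\le \E \min \big (\ee^{-\nu t}M(0)^p+C_p'\nu^{-p},n\big )\ .$$
Letting $t\to \infty$, then $n\to \infty$, we get the first bound in \eqref{moments}. Lemma \ref{drift} now applies to $M$, which gives \eqref{massbal}, and to $M^2$, which gives $\E [M\mathcal D]\le \e_0\, \E M\le C\nu^{-1}$. The other two bounds follow.
\end{proof}

The next lemma is the only place where we use that $\kappa$ is large.

\begin{lemma}\label{negative}
We have
$$\E Y_-\le C\nu^{5/2}\ ,\qquad 2\nu\, \E Y=\e_1+2\nu\, \E Y_-\ ,\qquad \E \|F\|_{L^\infty}\le C\ .$$
\end{lemma}

\begin{proof}
The Hamiltonian part of \eqref{HW} conserves the momentum $(Du\vert u)$ and the energy $\kappa (|D|u\vert u)+\frac 12\|u\|_{L^4}^4$. Hence it conserves
$$\Phi (u):=2\kappa \||D|^{1/2}u_-\|^2+\tfrac 12\|u\|_{L^4}^4\ .$$
The noise and the friction do not act on $u_-$. The viscosity decreases the $L^4$ norm, because $\Rea (u_{xx}\vert\, |u|^2u)\le 0$. The drift of $\Phi (u)$ is therefore at most
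$$-4\kappa \nu Y_-+2\alpha |\beta |\, \|u\|_{L^3}^3+2\e_0M\ ,$$
where the last term is the It\^o correction. By \eqref{moments} and the Cauchy--Schwarz inequality,
$$\E \big [|\beta |\, \|u\|_{L^3}^3\big ]\le C\, \E \big [|\beta |\, M\, \|u\|_{H^1}\big ]\le C\nu^{-3/2}\ .$$
The density of the bracket is at most $C\|u\|_{L^3}^6\le CM^{5/2}\|u\|_{H^1}$, which is integrable. Lemma \ref{drift} gives $\kappa \nu\, \E Y_-\le C\nu^{-3/2}$. Since $\kappa \ge \nu^{-5}$, this is the first claim.

For both equations, the drift of $(Du\vert u)$ is $\e_1-2\nu (Y-Y_-)$, and its bracket has density at most $CM$. The second claim follows from Lemma \ref{drift}. Finally,
$$\|F\|_{L^\infty}\le C\big (\|u\|_{L^\infty}^2+\|v\|_{L^\infty}^2\big )\|u_-\|_{L^\infty}\le CM^{1/2}\|u\|_{H^1}\, Y_-^{1/2}\ ,$$
and the mean of the right hand side is at most $C\nu^{-1}\nu^{5/4}$.
\end{proof}

Lemmas \ref{masslemma} and \ref{negative} show that the process
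\begin{equation}\label{Z}
Z:=1+|\beta |+\nu Y+\|F\|_{L^\infty}\quad \text{satisfies}\quad \E Z\le C\ .
\end{equation}

\subsection{The Lax pair and two resolvent functions}
In this subsection, $v$ is any smooth element of $L^2_+$. The Hankel operator $H_v$ is the antilinear operator on $L^2_+$ given by $H_vf=\Pi (v\overline f)$. In Fourier variables,
$$(H_vf\vert g)=\sum_{j,k\ge 0}\hat v(j+k)\, \overline{\hat f(k)}\, \overline{\hat g(j)}=(H_vg\vert f)\ .$$
Thus $H_v^2$ is linear, nonnegative and of trace class, with
\begin{equation}\label{trace}
{\rm Tr}\, H_v^2=\sum_{k\ge 0}(k+1)|\hat v(k)|^2\ ,\qquad H_v1=v\ ,\qquad (H_v^21\vert 1)=\|v\|^2\ .
\end{equation}
Note also that $\|H_{\Pi \varphi}\|\le \|\varphi \|_{L^\infty}$ for every bounded $\varphi$.

We write $H=H_v$ and $Tf=\Pi (|v|^2f)$, so that $T1=H^21$. The Lax pair of \cite{GG1} rests on the identity
\begin{equation}\label{lax}
H_{\Pi (|v|^2v)}=TH+HT-H^3\ .
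\end{equation}
Here is its proof. Decompose $v\overline f=Hf+g$. Then $\overline g\in L^2_+$, so that $v\overline g=\Pi (v\overline g)=Tf-H^2f$. Hence
$$\Pi (|v|^2v\overline f)=THf+H(v\overline g)=THf+HTf-H^3f\ .$$

For $\Ima z>0$, let $R:=(H^2-z)^{-1}$. By antilinearity, $RH=HR^*$. We introduce
$$h=h(z;v):=(R1\vert 1)\ ,\qquad b=b(z;v):=(Rv\vert 1)=(RH1\vert 1)\ .$$
Up to a change of variable, $h$ is the generating function of the conservation laws used in \cite{GG2}. Both $h$ and $b$ are smooth functions of $v\in H^1\cap L^2_+$. We denote their real derivatives in a direction $\varphi$ by $h'[\varphi ]$, $b'[\varphi ]$.

\begin{lemma}\label{exact}
The derivatives of $h$ and $b$ in the direction $iDv$ vanish. For $X=-i\Pi (|v|^2v)$,
\begin{equation}\label{szegodir}
h'[X]=0\ ,\qquad b'[X]=-izb-i(v\vert 1)\ .
\end{equation}
For a constant function $w\in \C$,
\begin{equation}\label{zerodir}
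b'[w]=-w\, zh^2-\overline w\, b^2\ .
\end{equation}
\end{lemma}

\begin{proof}
Translating $v$ conjugates $H$ by a unitary operator which fixes $1$. This leaves $h$ and $b$ unchanged, and proves the first statement.

By \eqref{lax} and antilinearity, $(H^2)'[X]=-i[T,H^2]$, hence $R'[X]=i(RT-TR)$. Since $T1=H^21$,
$$h'[X]=i(RH^21\vert 1)-i(R1\vert H^21)=0\ .$$
Since $X=-iTv$,
$$b'[X]=-i(TRv\vert 1)=-i(H^2Rv\vert 1)=-i(v\vert 1)-izb\ .$$

Next, $H_wf=w(1\vert f)$, so that $(H^2)'[w]f=w(f\vert v)+\overline w(f\vert 1)v$. Consequently
$$b'[w]=wh-w(Rv\vert v)h-\overline wb^2\ .$$
Finally, $(Rv\vert v)=(HR^*1\vert H1)=(H^21\vert R^*1)=1+zh$.
\end{proof}

\begin{remark}
Under the Szeg\H{o} flow with friction only, Lemma \ref{exact} gives
$$\dot b=-izb+(\alpha zh^2-i)\beta +\alpha b^2\overline \beta \ .$$
For a plane wave of mass $M$, we have $h=(M-z)^{-1}$. Setting $z=M+i\lambda$, the relation $\alpha zh^2=i$ becomes $\lambda^2+\alpha \lambda -i\alpha M=0$. This is the characteristic equation found by linearisation in \cite[Section 4.2]{GG4}. Its unstable root has size $\sqrt M$, which motivates the choice $\Ima z\simeq \sqrt{\Rea z}$ below.
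\end{remark}

For $\eta \in \{1,2,4,8,\dots \}$, consider the finite set
$$\mathcal G_\eta :=\{ j\eta +i\eta \ ;\ j\in \Z\ ,\ \eta \le j\le 4\eta \}\ .$$
Its points satisfy $\Ima z=\eta$ and $\eta^2\le |z|\le 5\eta^2$.

\begin{lemma}\label{bounds}
Let $z\in \mathcal G_\eta$ and $Y=\||D|^{3/2}v\|^2$. With an absolute constant $C$,
\begin{align}
&|b|\le C\ ,\qquad |b'[\varphi ]|+\eta |h'[\varphi ]|\le C\|H_\varphi \|\ ,\label{first}\\
&|b''[\varphi ,\varphi ]|+\eta |h''[\varphi ,\varphi ]|\le C\|H_\varphi \|^2\ ,\label{second}\\
&|b'[D^2v]|+\eta |h'[D^2v]|\le CY\ .\label{visc}
\end{align}
\end{lemma}

\begin{proof}
We have $\|R\|\le \eta^{-1}$ and $\|H^2R\|=\|I+zR\|\le 6\eta$, and the same bounds hold for $R^*$. Since $\|HRf\|^2=(H^2Rf\vert Rf)$, we obtain
\begin{equation}\label{res}
\|R\|\le \eta^{-1}\ ,\qquad \|HR\|+\|RH\|\le C\ ,\qquad \|HRH\|\le C\eta \ .
\end{equation}
With $V=H_\varphi$, the derivatives of these four operators in the direction $\varphi$ are
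\begin{align*}
R'&=-RV(HR)-(RH)VR\ ,\\
(RH)'&=RV-RV(HRH)-(RH)V(RH)\ ,\\
(HR)'&=VR-(HR)V(HR)-(HRH)VR\ ,\\
(HRH)'&=V(RH)+(HR)V-(HR)V(HRH)-(HRH)V(RH)\ .
\end{align*}
As $\eta \ge 1$, each derivative obeys the bound \eqref{res} of the original operator, multiplied by $C\|V\|$. The right hand sides only involve $V$ and the same four operators, so the argument can be repeated. This proves \eqref{first} and \eqref{second}.

Now let $V=H_{D^2v}$. Observe that $\sum_{j,k\ge 0}(j+k)^2|\hat v(j+k)|^2\le 2Y$. By the Cauchy--Schwarz inequality,
$$\|DHf\|\le \sqrt{2Y}\, \|f\|\ ,\qquad |(Vf\vert g)|\le \sqrt{2Y}\big (\|Df\|\, \|g\|+\|f\|\, \|Dg\|\big )\ .$$
Let $f_0$ stand for $R1$ or $R^*1$, let $f_1$ stand for $HR1$ or $HR^*1=RH1$, and let $f_2=HRH1$. For $j=0,1,2$ we have
$$\|f_j\|\le C\eta^{j-1}\ ,\qquad \|Df_j\|\le CY^{1/2}\eta^{j-2}\ .$$
For $j=1,2$, the second bound holds because $f_j=Hf_{j-1}$. For $j=0$, it follows from $zR1=H(HR1)-1$ and $|z|\ge \eta^2$. Thus
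$$|(Vf_j\vert f_l)|\le CY\eta^{j+l-3}\ ,\qquad |(V1\vert f_0)|\le CY\eta^{-2}\ .$$
It remains to write
\begin{align*}
h'[D^2v]&=-(VHR1\vert R^*1)-(HR^*1\vert VR1)\ ,\\
b'[D^2v]&=(V1\vert R^*1)-(VHRH1\vert R^*1)-(HR^*1\vert VRH1)\ .
\end{align*}
These are bounded by $CY\eta^{-2}$ and $CY\eta^{-1}$ respectively.
\end{proof}

\section{Instability of large states}

\subsection{The spectral measure cannot concentrate}
The function $h$ is the Cauchy transform of the spectral measure of $H_v^2$ at the vector $1$. The following estimate says that this measure is unlikely to have a heavy atom at a large eigenvalue.

\begin{proposition}\label{key}
For every $\eta \in \{1,2,4,\dots \}$ and every $\theta \in (0,1]$,
$$\Pr \Big (\max_{z\in \mathcal G_\eta}|h(z;v(0))|\ge \frac \theta \eta \Big )\le \frac{C}{\sigma_0\, \theta^2\sqrt \eta}\ .$$
\end{proposition}

\begin{proof}
For a complex martingale, we denote by $\langle \cdot \rangle$ the sum of the brackets of its real and imaginary parts. Fix $z\in \mathcal G_\eta$, and set $h_t=h(z;v(t))$, $b_t=b(z;v(t))$. Apply It\^o's formula to \eqref{eqv}. The first two terms of the drift in \eqref{eqv} are handled by Lemma \ref{exact}. The other ones and the It\^o correction are handled by Lemma \ref{bounds}. With $Z$ as in \eqref{Z}, we get
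\begin{align}
dh_t&=\gamma_t\, dt+dn_t\ ,& |\gamma_t|&\le C\eta^{-1}Z_t\ ,& d\langle n\rangle_t&\le C\eta^{-2}\, dt\ ,\label{itoh}\\
db_t&=(-izb_t+\Gamma_t)\, dt+dN_t\ ,& |\Gamma_t|&\le CZ_t\ ,& d\langle N\rangle_t&\le C\, dt\ ,\label{itob}
\end{align}
where $n$ and $N$ are continuous martingales starting from $0$. The contributions of the different $B_k$ to $\langle N\rangle$ add up. Keeping only $k=0$ and using \eqref{zerodir},
\begin{equation}\label{lower}
\frac{d\langle N\rangle_t}{dt}\ge \frac{\sigma_0^2}2\big (|b'[1]|^2+|b'[i]|^2\big )=\sigma_0^2\big (|zh_t^2|^2+|b_t|^4\big )\ge \sigma_0^2\eta^4|h_t|^4\ .
\end{equation}

Let $A$ be the event in the statement. Split it into disjoint events $A_z\in \mathcal B_0$, $z\in \mathcal G_\eta$, such that $|h(z;v(0))|\ge \theta /\eta$ on $A_z$. Set
$$\tau :=\frac 1\eta \ ,\qquad I:=\int_0^\infty \ee^{-\eta t}Z_t\, dt\ .$$
The variable $I$ does not depend on $z$, and $\E I\le C/\eta$ by \eqref{Z}. We estimate $\Pr (A_z)$ in three steps.

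\smallskip
First, $h_t$ moves little before time $\tau$. Let $A_z'$ be the part of $A_z$ on which $\sup_{t\le \tau}|h_t-h_0|>\theta /(2\eta )$. On $A_z'$, either $\int_0^\tau |\gamma_t|\, dt$ or $\sup_{t\le \tau}|n_t|$ exceeds $\theta /(4\eta )$. By \eqref{itoh}, the first alternative implies $I\ge c\theta$. The inequalities of Markov and Doob give
\begin{equation}\label{step1}
\Pr (A_z')\le \frac C\theta \, \E [\one_{A_z}I]+\frac{C}{\theta^2\eta}\, \Pr (A_z)\ .
\end{equation}

Second, we use that $b_t$ is bounded. Since $|\ee^{izt}|=\ee^{-\eta t}$, the process
$$L_t:=\one_{A_z}\int_0^t\ee^{izs}\, dN_s$$
is a continuous martingale, bounded in $L^2$. By \eqref{itob},
$$d(\ee^{izt}b_t)=\ee^{izt}(\Gamma_t\, dt+dN_t)\ ,$$
and $\ee^{izt}b_t\to 0$ as $t\to +\infty$ by \eqref{first}. Therefore
$$L_\infty =-\one_{A_z}(b_0+J)\ ,\qquad J:=\int_0^\infty \ee^{izs}\Gamma_s\, ds\ ,\qquad |J|\le CI\ .$$
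As $\E [L_\infty \vert \mathcal B_0]=0$, we have $b_0=-\E [J\vert \mathcal B_0]$ on $A_z$. We infer
\begin{equation}\label{step2}
\E |L_\infty |\le 2\, \E \big [\one_{A_z}|J|\big ]\le C\, \E [\one_{A_z}I]\ .
\end{equation}

Third, we compare this with the size of the bracket, as in the weak type inequality of Burkholder \cite{Bu}. On $A_z\setminus A_z'$, we have $|h_t|\ge \theta /(2\eta )$ for $t\le \tau$. Hence \eqref{lower} gives
$$\langle L\rangle_\infty \ge Q:=\frac{\sigma_0^2\theta^4}{16\, \ee^2\eta}\qquad \text{on }A_z\setminus A_z'\ .$$
Let $S\le \infty$ be the first time at which $|L_t|=\sqrt Q/2$. On $A_z\setminus A_z'$, either $S<\infty$ or $\langle L\rangle_S\ge Q$. By Doob's inequality,
$$\Pr (S<\infty )\le 2Q^{-1/2}\, \E |L_\infty |\ .$$
Since $L$ vanishes outside $A_z$,
$$\Pr (\langle L\rangle_S\ge Q)\le Q^{-1}\, \E |L_S|^2\le \tfrac 14\Pr (A_z)\ .$$
Together with \eqref{step2}, this shows that
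\begin{equation}\label{step3}
\Pr (A_z\setminus A_z')\le \frac 14\Pr (A_z)+\frac{C\sqrt \eta}{\sigma_0\theta^2}\, \E [\one_{A_z}I]\ .
\end{equation}

We add \eqref{step1} and \eqref{step3}, and sum over $z$. Because the events $A_z$ are disjoint, the cardinality of $\mathcal G_\eta$ does not appear, and
$$\frac 34\Pr (A)\le \frac{C}{\sigma_0\theta^2\sqrt \eta}+\frac C{\theta \eta}+\frac C{\theta^2\eta}\ .$$
The last two terms are dominated by the first one.
\end{proof}

\subsection{A large mass produces a heavy atom}
The link with the mass is the following deterministic fact.

\begin{lemma}\label{atom}
Let $m\ge 2$ and $r\ge 2$. Assume that $\|v\|^2\ge m$ and $Y\le r^3m/8$. Then there exist $\eta \in \{1,2,4,\dots \}$ and $z\in \mathcal G_\eta$ such that
$$\eta^2\ge \frac m8\ ,\qquad |h(z;v)|\ge \frac 1{4r\eta}\ .$$
\end{lemma}

\begin{proof}
By \eqref{trace} and H\"older's inequality,
$${\rm Tr}\, H^2\le \|v\|^2+\|v\|^{4/3}Y^{1/3}\le \Big (1+\frac r2\Big )\|v\|^2\le r\|v\|^2\ .$$
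Let $\rho_j^2$ be the distinct positive eigenvalues of $H^2$, and let $w_j$ be the squared norm of the projection of $1$ onto the corresponding eigenspace. Then
$$\sum_jw_j\le 1\ ,\qquad \sum_j\rho_j^2\le r\|v\|^2\ ,\qquad \sum_j\rho_j^2w_j=\|v\|^2\ .$$
In the last sum, the indices with $\rho_j^2<\|v\|^2/2$ contribute less than $\|v\|^2/2$. Those with $w_j<1/(2r)$ contribute at most $\|v\|^2/2$. Hence some $j$ satisfies both $\rho_j^2\ge m/2$ and $w_j\ge 1/(2r)$.

Choose the dyadic integer $\eta$ such that $\eta^2\le \rho_j^2<4\eta^2$, and then $z\in \mathcal G_\eta$ such that $|\Rea z-\rho_j^2|\le \eta$. All the spectral contributions to $\Ima h$ are nonnegative, so that
$$\Ima h(z;v)\ge \frac{w_j\, \eta}{(\rho_j^2-\Rea z)^2+\eta^2}\ge \frac 1{4r\eta}\ . \qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $m\ge 2$ and $r\ge 2$. We combine Lemma \ref{atom} with Proposition \ref{key} for $\theta =1/(4r)$, and sum over the dyadic $\eta$ such that $\eta^2\ge m/8$. Since $\E Y\le C/\nu$ by Lemma \ref{negative}, we get
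$$\Pr (\|v\|^2\ge m)\le \frac{Cr^2}{\sigma_0\, m^{1/4}}+\Pr \Big (Y>\frac{r^3m}8\Big )\le \frac C{\sigma_0}\Big (\frac{r^2}{m^{1/4}}+\frac 1{\nu r^3m}\Big )\ .$$
If $m\le \nu^{-4/3}$, we may take $r=2\nu^{-1/5}m^{-3/20}$, which yields
$$\Pr (\|v\|^2\ge m)\le C\sigma_0^{-1}\, \nu^{-2/5}\, m^{-11/20}\ .$$
We use this bound for $2\le m\le m_*:=\nu^{-64/63}$. For larger $m$, we use \eqref{moments} with $p=64$, in the form
$$\int_{m_*}^\infty \Pr (\|v\|^2\ge m)\, dm\le \E \big [M\one_{M\ge m_*}\big ]\le m_*^{-63}\, \E M^{64}\le C\ .$$
Altogether,
$$\E \|v\|^2\le C+C\sigma_0^{-1}\, \nu^{-2/5}\, m_*^{9/20}\le C\sigma_0^{-1}\, \nu^{-6/7}\ .$$
Since $\E \|u_-\|^2\le \E Y_-\le C$, Theorem \ref{main} is proved. \qed

\section{The two cascades}

\subsection{Proof of Theorem \ref{cascade}}
Theorem \ref{main} reads $\nu\, \E M\le C\delta^3$. Lemma \ref{negative} gives
\begin{equation}\label{energybal}
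2\nu\, \E \||D|^{3/2}u\|^2=\e_1+4\nu\, \E Y_-=\e_1+O(\nu^{7/2})\ .
\end{equation}
By H\"older's inequality,
\begin{equation}\label{small}
\nu\, \E \|Du\|^2\le (\nu\, \E M)^{1/3}\big (\nu\, \E \||D|^{3/2}u\|^2\big )^{2/3}\le C\delta \ .
\end{equation}
The first statement of the theorem follows from \eqref{massbal}, \eqref{energybal}, \eqref{small} and the inequality $\||D|^{3/2}P_Ku\|^2\le K\|Du\|^2$.

For a bounded function $\chi :\Z \to \R$, set
$$\mathcal F[\chi ]:=-2\, \E\, \Ima (|u|^2u\, \vert\, \chi (D)u)\ .$$
The integrand is bounded by a multiple of $M^{3/2}\|u\|_{H^1}$, so it is integrable. Adding a constant to $\chi$ does not change $\mathcal F[\chi ]$, so we may replace $\chi$ by $\tilde \chi :=\chi -\chi (0)$. The friction does not act on $(\tilde \chi (D)u\vert u)$. For both equations, Lemma \ref{drift} applied to this functional gives
$$\mathcal F[\chi ]=\sum_k\tilde \chi (k)\sigma_k^2-2\nu \sum_k\tilde \chi (k)k^2\, \E |\hat u(k)|^2\ .$$
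In view of \eqref{small},
\begin{equation}\label{flux}
\Big |\mathcal F[\chi ]-\sum_k(\chi (k)-\chi (0))\sigma_k^2\Big |\le C\delta \, \sup |\chi |\ .
\end{equation}
The choices $\chi (k)=\one_{|k|\le K}$ and $\chi (k)=|k|\one_{|k|\le K}$ prove the second statement.

Finally, take $\chi (k)=\sin (k\ell )$, and write $u_\ell :=u(\cdot +\ell )$. Then $\chi (D)u=(u_\ell -u_{-\ell })/(2i)$. After a change of variable,
$$2\, \Ima (|u|^2u\, \vert\, \chi (D)u)=\int_\T (|u|^2-|u_\ell |^2)\, \Rea (u\overline{u_\ell })\, \frac{dx}{2\pi}\ .$$
We insert $2\Rea (u\overline{u_\ell })=|u|^2+|u_\ell |^2-|\Delta_\ell u|^2$. Since $|u|^4$ and $|u_\ell |^4$ have the same integral,
$$\mathcal F[\chi ]=-\frac 12\, \E \int_\T \Delta_\ell (|u|^2)\, |\Delta_\ell u|^2\, \frac{dx}{2\pi}\ .$$
The third statement follows from \eqref{flux} and $\sum_k\sigma_k^2\sin (k\ell )=\e_1\ell +O(|\ell |^3)$. \qed

\medskip
The cascade is also visible on the high Sobolev norms, which would all have a mean square of order $\nu^{-1}$ without the cubic term.

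\begin{corollary}
Under \eqref{range}, for every $s>\frac 32$, there exists $c_s>0$ such that every stationary solution of \eqref{HW} or of \eqref{S} satisfies
$$\E \|u\|_{H^s}^2\ge c_s\, \nu^{-1}\, \delta^{-(2s-3)}\ .$$
\end{corollary}

\begin{proof}
By \eqref{energybal} and H\"older's inequality,
$$\frac{\e_1}{2\nu}\le \E \||D|^{3/2}u\|^2\le (\E M)^{1-\frac 3{2s}}\big (\E \|u\|_{H^s}^2\big )^{\frac 3{2s}}\ ,$$
and $\E M\le C\delta^3/\nu$.
\end{proof}

\subsection{A case without cascade}
Suppose that $\sigma_0=0$ and that only the mode $k=1$ is forced. Then $u=c(t)\, \ee^{ix}$ solves \eqref{HW} as soon as
$$dc+(i\kappa c+i|c|^2c+\nu c)\, dt=\sigma_1\, dB_1\ ,$$
and it solves \eqref{S} if the term $i\kappa c$ is omitted. The Hamiltonian terms only rotate $c$, so the centred complex Gaussian law with $\E |c|^2=\sigma_1^2/(2\nu )$ is invariant. For the corresponding stationary solution, $\nu\, \E \|u\|^2=\sigma_1^2/2$, the friction is inactive, and all the fluxes vanish.

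Thus the conclusions of Theorems \ref{main} and \ref{cascade} do not follow from the balance laws alone. They show that any additional noise on the zero mode with $\sigma_0\gg \nu^{1/7}$ destroys this state, and leaves only stationary states which carry the dual cascade.

\end{document}
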